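\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{construction}[theorem]{Theorem-Construction}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\OO{\mathcal{O}}
\def\QQ{\mathcal{Q}}
\def\FF{\mathcal{F}}
\def\M{\mathcal{M}}
\def\Mb{\overline{\mathcal{M}}}
\def\aa{\mathfrak{a}}
\def\XX{\mathbf{X}}
\def\RR{\mathbf{R}}
\def\KU{\mathbf{KU}}
\def\TMF{\mathbf{TMF}}
\def\Tmf{\mathbf{Tmf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Glo}{Glo}
\DeclareMathOperator*{\colim}{colim}

\title[Equivariant elliptic cohomology at the cusp]{Equivariant elliptic cohomology at the cusp: Tate curves, toric degenerations, and $Tmf$ for compact Lie groups}
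\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend equivariant elliptic cohomology over the cusp of the moduli stack of elliptic curves. This gives genuine equivariant $E_\infty$ forms of $Tmf$ and $tmf$, compatibly for all compact Lie groups. We prove that all fixed point spectra of equivariant $Tmf$ are dualizable $Tmf$-modules, and we compute examples.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic cohomology theory is an even periodic ring spectrum whose formal group is identified with that of an elliptic curve. By the theorem of Goerss, Hopkins and Miller (see \cite{dfhh}), such theories form a sheaf of $E_\infty$-rings on the compactification $\Mb$ of the moduli stack $\M$ of elliptic curves. Its sections over $\M$ and $\Mb$ are $TMF$ and $Tmf$, and the connective cover of $Tmf$ is $tmf$. The cusp makes a large difference. Since $\Mb$ is proper, $Tmf$ has finitely generated homotopy groups, and it sees holomorphic modular forms, while $TMF$ allows arbitrary poles.

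\vspace{3mm}
Over $\M$, the equivariant theory is by now well developed. It began in characteristic $0$, with Grojnowski \cite{groj} and Greenlees \cite{grat}. Hu, Kriz and Somberg \cite{hks} built $\Z/p^r$-spectra from the torsion of elliptic curves and of $p$-divisible groups, and Lurie's tempered cohomology \cite{ell3} treats all finite groups. Following Lurie's outline \cite{survey}, Gepner and Meier \cite{gm} defined equivariant $TMF$ for all compact Lie groups. Gepner, Linskens and Pol \cite{glp} showed that it is represented by a global $E_\infty$-ring $\TMF$. By a {\em global $E_\infty$-ring} we mean a commutative algebra in the $\infty$-category of global spectra \cite{schwede}. It gives an $E_\infty$-ring in genuine $G$-spectra for each compact Lie group $G$, compatibly with change of groups. (Norms are not part of this structure.)

\vspace{3mm}
These constructions use the group law of the curve, and so they stop at the cusp. The difficulty is visible in an example studied in \cite[Section 8]{hks}. The $p^r$-torsion of the Tate curve has coordinate ring
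\begin{equation}\label{ekm}
\prod_{i=0}^{p^r-1}\Z((q))[t]/(t^{p^r}-q^i),
\end{equation}
and its group law involves division by $q$. This cannot be avoided: the ring is ramified along $q=0$ even where $p$ is invertible, so it does not extend to a finite flat group scheme over $\Z[[q]]$. The nodal cubic is not a group either. To our knowledge, it has remained open whether $Tmf$ has an equivariant refinement for compact Lie groups extending $\TMF$.

\vspace{3mm}
In this paper we construct one. Our main result, Theorem \ref{tmain}, gives a global $E_\infty$-ring $\Tmf$ with underlying ring $Tmf$, such that
$$\Tmf[\Delta^{-24}]\simeq\TMF,$$
and such that {\em $\Tmf^G$ is a dualizable $Tmf$-module for every compact Lie group $G$}. In particular, the equivariant $Tmf$-cohomology groups of any finite $G$-spectrum are finitely generated. The connective cover is a global form of $tmf$.

The theory has the values one would hope for. We have $\Tmf^{U(1)}\simeq Tmf\vee\Sigma Tmf$, and the twists by multiples of the standard character are computed by the cohomology of the universal generalized elliptic curve. For finite abelian groups we obtain integral models of the compactified modular curves. For any finite group, the value at the cusp is orbifold Tate K-theory with non-negative powers of $q$.

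\vspace{3mm}
The method is as follows. For a compact abelian group $A$, the scheme $\Hom(A^*,E)$ of the Tate curve $E$ has many toric models over $\Z[[q]]$, given by polyhedral decompositions of $A$ itself. We do not select one. The system of all of them is functorial in $A$, and they all have the same coherent cohomology. Their charts are monoid rings, so the whole system lifts to K-theory. The result is not a group object, but it satisfies the weaker axioms recently isolated by Linskens, Meier and Neugebauer \cite{lmn}, and we use their theorem to pass to genuine spectra. For non-abelian groups, the theory is an infinite limit over abelian subgroups, so neither finiteness nor the comparison with $\TMF$ is formal. We prove both by an averaging argument on the flag manifold.

\vspace{3mm}
Several ingredients are due to others. The toric models are those of Raynaud \cite[VII]{dr} and Mumford \cite{mumford}, and the idea of using all of them at once comes from logarithmic abelian varieties \cite{kkn}. Lurie \cite[Section 4.3]{survey} sketched the toric Tate curve over $KU[[q]]$ and the resulting construction of non-equivariant $Tmf$. The closest earlier work is that of Davies and Linskens \cite{dl}. By a different method, they construct the oriented Tate curve over $KU((q))$, the spectral compactification of $\M$, and a global $q$-expansion map with $q$ inverted. Hill and Lawson \cite{hl} extended $TMF$ with level structure over the cusps. Equivariant Tate K-theory goes back to Devoto \cite{devoto} and Ganter \cite{ganter} for finite groups; see Luecke \cite{luecke} for compact Lie groups. Connective models for particular fixed point spectra were studied by Chua \cite{chua} and by Bauer and Meier \cite{bm}. The dualizability of $\TMF^G$ was conjectured in \cite{gm}, and is quoted in \cite{ly} from forthcoming work of Gepner and Meier. We need it, so we prove it along with the statement at the cusp. The averaging operator we use is that of Weyl and Demazure.

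\vspace{3mm}
Section \ref{storic} contains the algebraic preliminaries, and Section \ref{sspec} lifts them to connective K-theory. In Section \ref{sor} we construct global Tate K-theory over $\Z[[q]]$. Section \ref{snonab} proves finiteness for all compact Lie groups. In Section \ref{stmf} we define $\Tmf$ and prove the main theorem. Section \ref{sex} contains the computations.

\section{On toric models of the Tate curve}\label{storic}

Let $A$ be a compact abelian Lie group, $A^*$ its character group, and $\Lambda=\Hom(A^*,\Z)$. A {\em grid} on $A$ is a finite generating set $\Phi\subset A^*$ with $0\in\Phi=-\Phi$. A morphism $(A',\Phi')\to(A,\Phi)$ is a homomorphism $\varphi:A'\to A$ with $\varphi^*\Phi\subseteq\Phi'$. The {\em standard grid} on $U(1)^r$ consists of $0$, the coordinate characters, and their negatives.

Consider an extension of abelian groups
$$0\to\Z\to P\to A^*\to0,$$
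and write $q\in P$ for the image of $1$. Put
$$\aa_P=\{\xi\in\Hom(P,\R)\mid\xi(q)=1\}.$$
Reduction modulo $\Z$ makes $\aa_P$ the universal cover of a component of $A=\Hom(A^*,\R/\Z)$, with deck group $\mathrm{Aut}(P)=\Lambda$. In this way, the groupoid of extensions is equivalent to the fundamental groupoid of $A$.

A {\em cell} is a non-empty subset of $\aa_P$ obtained by imposing, for each $m\in P$ lifting an element of $\Phi$, one of the conditions $\xi(m)\geq0$, $\xi(m)=0$, $\xi(m)\leq0$. The cells are compact rational polytopes, and they form a locally finite $\Lambda$-invariant decomposition of $\aa_P$. For a cell $\sigma$, let
\begin{equation}\label{emon}
M_\sigma=\{m\in P\mid\xi(m)\geq0\text{ for all }\xi\in\sigma\}.
\end{equation}
This monoid is finitely generated. The ring $\Z[M_\sigma]$ is a free $\Z[q]$-module, and $\Z[M_\sigma][q^{-1}]=\Z[P]$.

The {\em charts} $\Spec\Z[M_\sigma]$ glue to a scheme $Y_P$. It is the toric scheme of the fan of cones over the cells, times the diagonalizable group dual to the torsion of $P$. Its fiber over $q=0$ has one stratum for each cell, so $\Lambda$ acts freely on the $q$-adic completion $\widehat Y_P$. We set
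$$\widehat X(A,\Phi)=\coprod_{[P]}\widehat Y_P/\Lambda.$$

This is functorial. Given a morphism $(A',\Phi')\to(A,\Phi)$ and an extension $P'$ of $A'^*$, let $P$ be its pullback to $A^*$. The affine map $\aa_{P'}\to\aa_P$ carries cells into cells, and so gives a morphism $Y_{P'}\to Y_P$. The preimage of the chart of $\sigma$ is the union of the charts of the cells mapped into $\sigma$.

\begin{theorem}\label{ttoric}
The formal space $\widehat X(A,\Phi)$ is the completion of a flat projective $\Z[[q]]$-scheme $X(A,\Phi)$, functorial in $(A,\Phi)$, with the following properties.
\begin{enumerate}
\item[(a)] For the standard grid, $X(U(1)^r,\Phi)=C^r$, where $C$ is the Tate curve over $\Z[[q]]$ with irreducible nodal fiber.
\item[(b)] If $A'\subseteq A$ and $\Phi'$ is the restriction of $\Phi$, then $X(A',\Phi')\to X(A,\Phi)$ is finite.
\item[(c)] If $\Phi\subseteq\Psi$, then $f:X(A,\Psi)\to X(A,\Phi)$ is an isomorphism after inverting $q$, and $Rf_*\OO=\OO$.
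\item[(d)] Let $(A,\Phi)\to(T,\Phi'')$ be a surjection onto a torus, with kernel $A'$, and let $\Phi'$ be the restriction of $\Phi$. Then $X(A',\Phi')$ is the fiber of $X(A,\Phi)\to X(T,\Phi'')$ over the identity section $X(1)=\Spec\Z[[q]]$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove (a), (b) and (d) for $\widehat X$.

For $U(1)$, the cells are the integers and the intervals $[n,n+1]$. The chart of $[n,n+1]$ has ring $\Z[q,x,y]/(xy-q)$, with $x=t/q^n$ and $y=q^{n+1}/t$. This is the construction of $C$ in \cite[VII.1]{dr}. For $U(1)^r$, the cells are products. The minimum of a character on a product is the sum of the minima on the factors, and these are integers. So the ring of a product cell is the tensor product over $\Z[q]$ of the rings of its factors. This gives (a).

In (b), the preimage of $A'$ in $\aa_P$ is a locally finite disjoint union of affine subspaces $\aa_{P'}$, where $P'$ is a quotient of $P$. A cell $\sigma$ meets finitely many of them, each in a cell $\sigma'$ of $\Phi'$. The preimage of the formal chart of $\sigma$ is the disjoint union of the formal charts of these $\sigma'$. By duality for rational polyhedral cones, every element of $M_{\sigma'}$ has a positive multiple in the image of $M_\sigma$. Hence $\Z[M_{\sigma'}]$ is finite over $\Z[M_\sigma]$.

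In (d), the identity section lies in the formal chart of the vertex $0$, which is open and has ring $\Z[q][T^*]^\wedge_q$. The preimage of this chart is covered by the charts of the cells $\sigma$ lying over $A'$. Since $\Phi$ contains generators of $T^*$, these are exactly the cells of $(A',\Phi')$. For such a cell, each element of $T^*$ has a unique lift to $P$ which vanishes on $\sigma$. Thus $T^*$ is a subgroup of $M_\sigma$, and $M_\sigma/T^*$ is the monoid of $\sigma$ regarded as a cell for $A'$. This gives (d), and also shows that
\begin{equation}\label{efree}
\Z[M_\sigma]\text{ is a free }\Z[T^*]\text{-module.}
\end{equation}

Every pair $(A,\Phi)$ embeds in some $U(1)^r$ so that $\Phi$ is the restriction of the standard grid. By (a) and (b), $\widehat X(A,\Phi)$ is then finite over the completion of $C^r$. By Grothendieck's existence theorem, it is the completion of a scheme finite over $C^r$. Completion is fully faithful on proper $\Z[[q]]$-schemes, so we obtain functoriality, (a), (b) and (d). Flatness can be tested along $q=0$, because all closed points lie there.

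For (c), the formal charts extend to morphisms $\Spec\Z[M_\sigma]^\wedge_q\to X(A,\Phi)$. They are flat and cover all closed points, so they form a faithfully flat cover. Let $g:Y'\to\Spec\Z[M_\sigma]$ be the proper toric morphism given by the subdivision of $\sigma$ into cells of $\Psi$. The pullbacks of $f$ and $g$ to $\Z[M_\sigma]^\wedge_q$ are proper and have the same completion, so they agree. Now $g$ is an isomorphism over $\Spec\Z[P]$. Moreover, the weight $m$ part of $H^*(Y',\OO)$ is the integral cohomology of the cone over $\sigma$ relative to the convex subset where $m<0$ (see \cite[Section 3.5]{fulton}). This is $\Z$ in degree $0$ if $m\in M_\sigma$, and it vanishes otherwise. Hence $Rg_*\OO=\OO$, and (c) follows by descent.
\end{proof}

\section{Construction of the spectral models}\label{sspec}

Let $\Glo$ be the global orbit $\infty$-category of compact abelian Lie groups. Its objects are written $BA$, and $\Map(BA',BA)\simeq\Hom(A',A)\times BA$. The higher homotopies of these mapping spaces carry the orientation, so we must lift Theorem \ref{ttoric} to a functor which respects them.

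Since $BU(1)$ is an abelian group object of $\Glo$, the space
$$L_A=\Map(BA,BU(1))$$
is a connective $\Z$-module, functorially in $BA$. It has $\pi_0L_A=A^*$, and its identity component is $N=K(\Z,2)$. By Snaith's theorem, $KU=\mathbb S[N][\beta^{-1}]$, and this gives an $E_\infty$-map $\mathbb S[N]\to ku$. The functor
\begin{equation}\label{eku}
BA\mapsto KU\otimes_{\mathbb S[N]}\mathbb S[L_A]
\end{equation}
is the one attached to the oriented multiplicative group over $KU$ \cite[Section 6.5]{ell2}. Its Kan extension to $G$-spaces is equivariant K-theory \cite[Section 4]{gm}.

We use two results of Lurie \cite[Section 5.4]{dag12}. Let $k$ be a connective Noetherian $E_\infty$-ring, complete with respect to an ideal of $\pi_0k$. First, formal completion is fully faithful on spectral algebraic spaces which are proper and locally almost of finite presentation over $k$. Second, a formal space over $\Spf k$ with these properties is such a completion as soon as its base change to $\pi_0k$ is.

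\begin{construction}\label{tspec}
There is a functor $\XX$ from the $\infty$-category of pairs $(BA,\Phi)$ to flat spectral schemes over $ku[[q]]$, whose underlying scheme is $X$. Parts (a), (c) and (d) of Theorem \ref{ttoric} hold for $\XX$. The group $\Z/2$ acts on the functor $\XX$. The action is complex conjugation on $ku$, fixes $q$, and is induced on underlying schemes by the inversion of $A$.
\end{construction}

\begin{proof}
The quadruples $(A,\Phi,P,\sigma)$ form an ordinary category. A morphism from $(A',\Phi',P',\sigma')$ to $(A,\Phi,P,\sigma)$ is a morphism of pairs, together with a compatible map of extensions $P\to P'$ under which $\sigma'$ is carried into $\sigma$. Pulling back along the functor from $\Glo$ to its homotopy category gives an $\infty$-category of quadruples $(BA,\Phi,P,\sigma)$. On it we have the contravariant functor
\begin{equation}\label{echart}
S_\sigma=ku\otimes_{\mathbb S[N]}\mathbb S[L_A\times_{A^*}M_\sigma],
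\end{equation}
where the fiber product is taken in $E_\infty$-spaces. The submonoid $\N q\subseteq M_\sigma$ makes $S_\sigma$ an algebra over $ku[q]=ku[\N]$. A splitting $L_A\simeq N\times A^*$ shows that $\pi_*S_\sigma=\Z[M_\sigma][\beta]$. So $S_\sigma$ is flat and almost of finite presentation over $ku[q]$.

Let $\Spf S_\sigma$ be the $q$-adic formal spectrum, viewed as an \'etale sheaf on connective $E_\infty$-rings. The projection from quadruples to pairs is a cocartesian fibration: one pulls back $P'$ and takes the smallest cell containing the image of $\sigma'$. Left Kan extension along it therefore gives a functor
$$\widehat\XX(A,\Phi)=\colim_{(P,\sigma)}\Spf S_\sigma.$$
For fixed $P$, inclusions of faces give open immersions, and the colimit over $\sigma$ is a flat lift of $\widehat Y_P$. The remaining colimit is a disjoint union of quotients by the free action of $\Lambda$. Thus $\widehat\XX(A,\Phi)$ is a formal spectral algebraic space, flat and locally almost of finite presentation over $\Spf ku[[q]]$, whose base change to $\Z[[q]]$ is $\widehat X(A,\Phi)$. By Theorem \ref{ttoric} and Lurie's results, it algebraizes, uniquely and functorially. The algebraization is flat, since this can be tested along $q=0$.

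Parts (a) and (c) follow from the classical statements, because the homotopy sheaves of $\XX(A,\Phi)$ are $\OO[\beta]$. Part (d) can be checked on formal charts, where it follows from the classical statement and \eqref{efree}.

Finally, the construction depends only on the $\Z$-module $L_A$ and the subset $\Phi\subset\pi_0L_A$. This includes the ring $ku$, which is the connective cover of $\mathbb S[N][\beta^{-1}]$. It is functorial for all maps of $\Z$-modules which respect the grids and are invertible on $\pi_2$. The group $\{\pm1\}$ acts coherently on the identity functor of $\Z$-modules, and this gives the action of $\Z/2$.
\end{proof}

From now on we invert $\beta$, and regard $\XX(A,\Phi)$ as a nonconnective spectral scheme over $KU[[q]]$.

\section{Orientation. Global Tate K-theory.}\label{sor}

We recall the result which produces genuine spectra. Let $\QQ$ be a contravariant functor from $\Glo$ to presentably symmetric monoidal stable $\infty$-categories, and let $e:B1\to BU(1)$ be the unit. Consider the following conditions.
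\begin{enumerate}
\item[(P)] If $A\to T$ is a surjection onto a torus with kernel $A'$, then $\QQ(A)\otimes_{\QQ(T)}\QQ(1)\to\QQ(A')$ is an equivalence.
\item[(C)] The functor $e_*$ identifies $\QQ(1)$ with the $e_*\mathbf 1$-modules in $\QQ(U(1))$, and the fiber $\OO(-e)$ of $\mathbf 1\to e_*\mathbf 1$ is invertible.
\item[(O)] The map $e^*e_*\mathbf 1\to\mathbf 1^{S^1}$ given by $S^1=\Omega\Map(B1,BU(1))$ is an equivalence.
\end{enumerate}
In the language of \cite{lmn}, such a $\QQ$ is an oriented curval pal. The functoriality on $\Glo$ is its preorientation \cite[Theorem 1.3.6, Proposition 1.4.16]{lmn}.

\begin{theorem}\label{tlmn}
{\rm(\cite{lmn}, Theorem A and Sections 3, 4.)} If $\QQ$ satisfies (P), (C) and (O), then $BA\mapsto\mathrm{End}(\mathbf 1_{\QQ(A)})$ is the fixed point functor of an $E_\infty$-ring $\RR$ in global spectra for the family of compact abelian groups. For a torus $T$, the $\RR$-cohomology of finite $T$-spectra is the global sections of an exact symmetric monoidal contravariant functor $H_T$ with values in $\QQ(T)$. It takes $T/A_+$ to the direct image of $\mathbf 1_{\QQ(A)}$, and $S^\chi$ to $\chi^*\OO(-e)$ for $\chi\in T^*$. The construction is natural for maps $\QQ\to\QQ'$ which preserve $\OO(-e)$.
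\end{theorem}

We always extend $\RR$ to all compact Lie groups by right induction \cite[Section 4.5]{schwede}, which is lax symmetric monoidal. The cohomology spectrum of a $G$-space $Z$ is then
\begin{equation}\label{ekan}
\RR_G(Z)=\lim_{G/A\to Z}\RR^A,
\end{equation}
the limit being over orbits with abelian isotropy. An oriented elliptic curve $\mathbf E$ gives an example, $\QQ(A)=\QCoh(\Hom(A^*,\mathbf E))$. The universal one, over Lurie's moduli stack $\M^{or}$ of oriented elliptic curves \cite[Section 7]{ell2}, gives $\TMF$.

Now put
\begin{equation}\label{eq}
\QQ(A)=\colim_\Phi\QCoh(\XX(A,\Phi)),
\end{equation}
a filtered colimit of presentably symmetric monoidal $\infty$-categories along pullback functors. This is functorial on $\Glo$, because it is the left Kan extension from pairs. Indeed, for $\varphi:BA\to BA_1$ and a grid $\Phi_1$ on $A_1$, the grids containing $\varphi^*\Phi_1$ form a filtered poset, which gives the required cofinality. In the same way, by (c),
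$$\mathbf E_A=\XX(A,\Phi)[q^{-1}]$$
is independent of $\Phi$ and defines a functor on $\Glo$.

The categories in \eqref{eq} are compactly generated by perfect complexes. The pullback functors preserve these, and are fully faithful by (c) and the projection formula. Hence each functor
\begin{equation}\label{erho}
\rho^*:\QCoh(\XX(A,\Phi))\to\QQ(A)
\end{equation}
is fully faithful.

\begin{theorem}\label{ttate}
The functor \eqref{eq} satisfies (P), (C) and (O). Moreover, $\mathbf E=\mathbf E_{U(1)}$ is an oriented elliptic curve over $KU((q))$ lifting the Tate curve, and $\mathbf E_A\simeq\Hom(A^*,\mathbf E)$ as functors on $\Glo$. Denote the corresponding global $E_\infty$-rings by $\KU[[q]]$ and $\KU((q))$. There are $\Z/2$-equivariant maps
\begin{equation}\label{ecospan}
\TMF\longrightarrow\KU((q))\longleftarrow\KU[[q]],
\end{equation}
where $\Z/2$ acts trivially on $\TMF$.
\end{theorem}

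\begin{proof}
Identity sections are closed immersions, hence affine. So $\QCoh$ takes the fiber products of (d) to relative tensor products. The compatible pairs $(\Phi,\Phi'')$ in (d) map cofinally to the grids on each of $A$, $T$ and $A'$. Passing to the colimit gives (P).

Let $\mathbf C$ be $\XX(U(1),\Phi)$ for the standard grid. Its identity section lies in the smooth locus of $C$, so $\OO(-e)$ is a line bundle on $\mathbf C$. By (d) with $A=T=U(1)$, the identity section for any larger grid is pulled back from that of $\mathbf C$. This gives (C), and shows that (O) may be checked on $\mathbf C$.

The map in (O) is determined by the family of sections of $\mathbf C$ parametrized by $\Map(B1,BU(1))$. Before $\beta$ is inverted, it is a map of perfect $ku[[q]]$-modules, so it can be computed on $q$-adic completions. There, the family factors through the open chart given by the split extension and the vertex $0$, which is natural in $BA$. By \eqref{echart}, this chart has ring $(ku\otimes_{\mathbb S[N]}\mathbb S[L_A])[q]$. Thus the map in (O) is the base change to $KU[[q]]$ of the corresponding map for \eqref{eku}. It is an equivalence because the multiplicative group over $KU$ is oriented.

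By (a), the functor $BT\mapsto\mathbf E_T$ preserves products of tori. So $\mathbf E$ is a preoriented abelian group object. It is flat over $KU((q))$, with underlying scheme $C[q^{-1}]$, and is therefore a preoriented elliptic curve. Its Bott map is, up to a shift, the map of (O) on augmentation ideals, so it is oriented. By (d), $\mathbf E_A$ is the kernel of $\mathbf E_T\to\mathbf E_{T/A}$ whenever $A\subseteq T$. Hence $BA\mapsto\mathbf E_A$ is the extension of $\Hom(A^*,\mathbf E)$ to $\Glo$ which corresponds to this preorientation.

Inverting $q$ preserves $\OO(-e)$ and gives the second map in \eqref{ecospan}. The group $\Z/2$ acts on the pair consisting of $KU((q))$ and the oriented curve $\mathbf E$. So the classifying map
\begin{equation}\label{eclass}
\Spec KU((q))\to\M^{or}
\end{equation}
is $\Z/2$-invariant, and it gives the first map.
\end{proof}

\section{The case of non-abelian groups}\label{snonab}

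The limit \eqref{ekan} is infinite. In this section we show that it is nevertheless perfect, and that it commutes with inverting $q$.

\begin{theorem}\label{tfin}
Let $G$ be a compact Lie group.
\begin{enumerate}
\item[(i)] The $KU[[q]]$-module $\KU[[q]]^G$ is perfect, and
$$\KU[[q]]^G[q^{-1}]\simeq\KU((q))^G.$$
\item[(ii)] Let $\RR$ come from an oriented elliptic curve over an even weakly periodic $E_\infty$-ring $R$, where $\pi_0R$ is a regular Noetherian domain of finite dimension and characteristic $0$. Then $\RR^G$ is a perfect $R$-module, and its formation commutes with flat base change $R\to R'$.
\end{enumerate}
\end{theorem}

\begin{proof}
We treat both cases together, writing $\RR=\KU[[q]]$ and $R=KU[[q]]$ in case (i). Embed $G$ in $U(n)$ and put $Z=U(n)/G$, so that $\RR^G=\RR_{U(n)}(Z)$. Let $T$ be the diagonal torus, $W$ the Weyl group, and $F=U(n)/T$.

\vspace{2mm}
{\em Step 1: Localization.} For an abelian subgroup $A\subset U(n)$, define $\XX_A$ as follows. In case (ii), it is the spectral scheme of homomorphisms from $A^*$ to the curve. In case (i), it is $\XX(A,\Phi_A)$, where $\Phi_A$ consists of the weights of $A$ on $\mathbb C^n$, their negatives, and their differences. This is a functor of the orbit $U(n)/A$, and $\Gamma(\XX_A,\OO)=\RR^A$, using \eqref{erho} in case (i).

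Let $X$ be the underlying scheme of $\XX_T$. It is projective and flat over $\pi_0R$, and its generic fiber is the $n$th power of an elliptic curve, so it is integral. Let $\pi:X\to Y=X/W$ be the quotient. Every $A$ can be conjugated into $T$, and the resulting embedding is unique up to $W$. So the underlying schemes of the $\XX_A$ have compatible finite maps $\pi_A$ to $Y$. For $V\subseteq Y$ open and a $U(n)$-space $Z'$, put
$$\RR(Z';V)=\lim_{U(n)/A\to Z'}\Gamma(\pi_A^{-1}V,\OO_{\XX_A}).$$
This is a Zariski sheaf in $V$ with global sections $\RR_{U(n)}(Z')$, and it takes colimits in $Z'$ to limits. Each abelian subgroup has a fixed point on $F$, so
\begin{equation}\label{etot}
\RR(Z;V)\simeq\Tot\RR(Z\times F^{\bullet+1};V).
\end{equation}

For a finite $T$-complex $Z'$, let $\FF(Z')\in\QCoh(\XX_T)$ be the limit over $T/A\to Z'$ of the direct images of $\OO_{\XX_A}$. By induction on cells, its homotopy sheaves are coherent. Compact smooth $T$-manifolds are finite $T$-complexes, and
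$$\RR(Z\times F^{k+1};V)=\Gamma(\pi^{-1}V,\FF(Z\times F^k)).$$
Comparing values on orbits, we have $\FF(Z')=H_T(Z'_+)$ in case (ii), and $\FF(Z')=\rho_*H_T(Z'_+)$ in case (i), where $\rho_*$ is right adjoint to \eqref{erho}.

\vspace{2mm}
{\em Step 2: A Hopf algebroid.} For a root $\alpha$, let $D_\alpha\subset X$ be the preimage under $\alpha$ of the identity section. It is the underlying scheme of $\XX_{\ker\alpha}$, by (d) in case (i), so it is a Cartier divisor flat over $\pi_0R$.

The Bruhat filtration of $F$ has one quotient for each element of $W$, and each quotient is the sphere of a sum of roots. So $H_T(F_+)$ is an iterated extension of $n!$ tensor products of line bundles $\alpha^*\OO(-e)$. In case (i) these come from $\XX_T$, because the roots lie in $\Phi_T$. Since $\rho^*$ is fully faithful, so does $H_T(F_+)$. In both cases, then, $\FF(F)$ is locally free of rank $n!$. By Theorem \ref{tlmn} and the projection formula,
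\begin{equation}\label{ekun}
\FF(F)\otimes\FF(Z')\simeq\FF(F\times Z').
\end{equation}

Now let $V$ be affine and non-empty, and put
$$B=\pi_0\RR(F;V)=\OO_X(\pi^{-1}V),\qquad\Gamma=\pi_0\RR(F^2;V).$$
By \eqref{ekun}, $(B,\Gamma)$ is a Hopf algebroid with $\Gamma$ finite projective over $B$. Also by \eqref{ekun}, applying $\pi_t$ to the cosimplicial spectrum in \eqref{etot} gives the cobar complex of the comodule $M_t=\pi_t\RR(Z\times F;V)$.

Restriction to $F^T=W$ gives a map
$$\Gamma\to\prod_{w\in W}B,\qquad\gamma\mapsto(\gamma_w),$$
to the Hopf algebroid of the action of $W$, whose two units are $b\mapsto(b)_w$ and $b\mapsto(wb)_w$. By the Bruhat filtration, it is an isomorphism away from $D=\sum_{\alpha>0}D_\alpha$. In particular it is injective. The fixed points $w$ and $s_\alpha w$ are joined in $F$ by a path fixed by $\ker\alpha$, so
\begin{equation}\label{egkm}
\gamma_w=\gamma_{s_\alpha w}\quad\text{on }D_\alpha.
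\end{equation}

We claim that for $\gamma\in\Gamma$ and a section $f$ of $\OO_X(D)$ over $\pi^{-1}V$,
\begin{equation}\label{ereg}
\sum_{w\in W}\gamma_w\cdot wf\in B.
\end{equation}
The sum is a section of $\OO_X(D)$. Since $\OO_X(D)/\OO_X$ is flat over $\pi_0R$, it suffices to show that the sum is regular on the generic fiber. There the $D_\alpha$ are the distinct diagonals in a power of an elliptic curve in characteristic $0$. Fix $\alpha$ and group the terms in pairs. With $g=wf$, a pair is
$$\gamma_w(g+s_\alpha g)+(\gamma_{s_\alpha w}-\gamma_w)s_\alpha g.$$
The function $g$ has at most a simple pole along $D_\alpha$. The reflection $s_\alpha$ fixes $D_\alpha$ and acts by $-1$ on its normal bundle, so the first summand has no pole there. The second has none by \eqref{egkm}. This proves \eqref{ereg}.

\vspace{2mm}
{\em Step 3: A function of trace one.} By \eqref{ereg} with $\gamma=1$, the formula $f\mapsto\sum_wwf$ defines a map of coherent sheaves
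\begin{equation}\label{etr}
\pi_*\OO_X(D)\to\OO_Y.
\end{equation}
We show that it is onto. It suffices to check this over the completed strict henselization at each closed point of $Y$. Over that ring, $X$ splits into local pieces permuted transitively by $W$. So for a geometric point $x$ over a closed point of $X$, with stabilizer $W_x$, we need a section $f$ of $\OO_X(D)$ on the piece at $x$ with $\sum_{w\in W_x}wf=1$.

Suppose $\{1,\dots,n\}$ is partitioned into blocks, and let $W'$ be the group of permutations preserving each block. The Vandermonde determinant gives the identity
\begin{equation}\label{evan}
\sum_{w\in W'}wf_0=1,\qquad f_0=\prod\frac{z_j}{z_j-z_i},
\end{equation}
where the product is over pairs $i<j$ in the same block.

In case (ii), write $x=(x_1,\dots,x_n)$, and put $i,j$ in the same block when $x_i=x_j$. Then $W_x=W'$. Choose an \'etale coordinate on the curve at each of the distinct points, and let $z_i$ be the corresponding function on the $i$th factor. Within a block, $z_j-z_i$ is a local equation of the diagonal, so $f=f_0$ works.

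In case (i), $x$ lies over $q=0$. Lift it to a point $\tilde x$ of the toric scheme $Y_P$, where $\aa_P=\R^n$. The point $\tilde x$ lies in the stratum of a cell $\sigma$, and we choose the lift so that the barycenter $\xi$ of $\sigma$ is in $[0,1)^n$. Put $i,j$ in the same block when $\xi_i=\xi_j$. The stabilizer of $\xi$ in $W\ltimes\Z^n$ is then $W'$. The group $W_x$ is identified with the stabilizer of $\tilde x$, which preserves $\sigma$ and so lies in $W'$.

Let $z_i$ be the monomial of the $i$th coordinate character. For $i,j$ in the same block, the hyperplane where the $i$th and $j$th coordinates agree belongs to our arrangement and contains $\xi$, so it contains $\sigma$. Therefore $z_i/z_j$ is a unit on the chart of $\sigma$, and $1-z_i/z_j$ is an equation there for the corresponding $D_\alpha$. So every term of \eqref{evan} is a section of $\OO_X(D)$ at $x$. We take for $f$ the sum of the $wf_0$ over representatives of $W_x\backslash W'$.

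\vspace{2mm}
{\em Step 4: Vanishing.} Let $K$ be the fraction field of $B$. The dual algebra $\Gamma^\vee=\Hom_B(\Gamma,B)$ is the subring of the twisted group ring $K\rtimes W$ consisting of the $\sum k_w\cdot w$ with $\sum k_w\gamma_w\in B$ for all $\gamma\in\Gamma$. Since $\Gamma$ is finite projective, comodules are the same as $\Gamma^\vee$-modules, and the cobar complex computes $\mathrm{Ext}^*_{\Gamma^\vee}(B,-)$.

As $V$ is affine, Step 3 gives a section $f$ of $\OO_X(D)$ over $\pi^{-1}V$ with $\sum_wwf=1$. By \eqref{ereg},
$$d=\sum_w(wf)\cdot w$$
belongs to $\Gamma^\vee$. It satisfies $d(1)=1$, and $vd=d$ for $v\in W$. Hence $\delta bd=\delta(b)d$ for $\delta\in\Gamma^\vee$ and $b\in B$. So $b\mapsto bd$ is a $\Gamma^\vee$-linear section of the map $\Gamma^\vee\to B$, $\delta\mapsto\delta(1)$. Thus $B$ is projective, and every cobar complex is exact in positive degrees.

\vspace{2mm}
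{\em Step 5: Conclusion.} The spectral sequence of \eqref{etot} is now concentrated on the zero line. So $\pi_t\RR(Z;V)$ is the kernel of the first cobar differential $M_t\to\Gamma\otimes_BM_t$. This differential is $B^W$-linear, since the two units of $\Gamma$ agree on $B^W$. As $V$ varies, the kernels therefore form a coherent sheaf on $Y$.

Since $Y$ is proper over $\pi_0R$, the \v Cech spectral sequence of a finite affine cover shows that each $\pi_t\RR^G$ is a finitely generated $\pi_0R$-module. Since $\pi_0R$ is regular of finite dimension and $R$ is even and weakly periodic, $\RR^G$ is perfect.

Finally, let $R'=R[q^{-1}]$ in case (i), and let $R'$ be flat over $R$ in case (ii). Define $\RR'(-;V)$ by means of the base changes of the $\XX_A$. For $V$ affine, each term of the cosimplicial spectrum \eqref{etot} for $\RR'$ is the base change of the term for $\RR$. By flatness, its spectral sequence is again concentrated on the zero line, and $R'\otimes_R\RR(Z;V)\simeq\RR'(Z;V)$. Taking the finite limit over an affine cover of $Y$ finishes the proof.
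\end{proof}

\section{Equivariant $Tmf$}\label{stmf}

Using \eqref{ecospan}, we define the global $E_\infty$-ring
\begin{equation}\label{edef}
\Tmf=\TMF\times_{\KU((q))^{h\Z/2}}\KU[[q]]^{h\Z/2}.
\end{equation}
Fixed points commute with these limits. To analyze them, define a {\em gluing datum} to consist of
\begin{itemize}
\item a perfect complex $\mathcal G^\circ$ on $\M^{or}$;
\item a perfect $KU[[q]]$-module $M$ with a semilinear action of $\Z/2$;
\item an equivariant equivalence between $M[q^{-1}]$ and the pullback of $\mathcal G^\circ$ along \eqref{eclass}.
\end{itemize}
The first assertion of the next lemma is the gluing proposed in \cite[Section 4.3]{survey}; compare \cite{dl}.

\begin{lemma}\label{lglue}
The underlying $E_\infty$-ring of \eqref{edef} is $Tmf$. Every gluing datum defines a perfect complex $\mathcal G$ over the Goerss--Hopkins--Miller sheaf on $\Mb$. It restricts to $\mathcal G^\circ$ on $\M$, its homotopy sheaves pull back to $\pi_*M$ on $\Spec\Z[[q]]$, and
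\begin{equation}\label{esec}
\Gamma(\mathcal G)\simeq\Gamma(\mathcal G^\circ)\times_{M[q^{-1}]^{h\Z/2}}M^{h\Z/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $U=\Spec B\to\Mb$ be \'etale. Let $U^\circ=\Spec B^\circ$ be the part over $\M$, and let $\widehat B$ be the completion of $B$ along the cusp. The Tate curve identifies the completion of $\Mb$ along the cusp with the quotient stack of $\Spf\Z[[q]]$ by $\Z/2$, acting by inversion on the curve \cite[VII.2]{dr}. So the pullback of $U$ to $\Spf\Z[[q]]$ is $\Spf\widetilde B$, where $\widetilde B$ is a Galois $\Z/2$-extension of $\widehat B$.

Since $\Spf\widetilde B$ is \'etale over $\Spf\Z[[q]]$, it lifts functorially to an even $q$-complete $KU[[q]]$-algebra $K_U$ with $\Z/2$-action and $\pi_0K_U=\widetilde B$. The two maps $\Spec\widetilde B\to\Mb$ are identified after completion, hence also before. As $U^\circ$ is \'etale over $\M$, the map \eqref{eclass} therefore lifts to an invariant map $\OO_{\M^{or}}(U^\circ)\to K_U[q^{-1}]$. Put
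$$\mathcal G(U)=\mathcal G^\circ(U^\circ)\times_{(M\otimes K_U[q^{-1}])^{h\Z/2}}(M\otimes K_U)^{h\Z/2},$$
with tensor products over $KU[[q]]$.

By Galois descent, the homotopy groups of the three terms are finitely generated modules over $B^\circ$, $\widehat B[q^{-1}]$ and $\widehat B$, and the middle one is the base change of each of the others. By formal gluing \cite[Tag 05E5]{stacks}, such a triple comes from a unique finitely generated $B$-module $J$, and
$$0\to J\to(J\otimes_B B^\circ)\oplus(J\otimes_B\widehat B)\to J\otimes_B\widehat B[q^{-1}]\to0$$
is exact. So $\pi_t\mathcal G(U)$ is the glued module. This description is compatible with \'etale base change, so $\mathcal G$ is a sheaf with coherent homotopy sheaves.

Let $U_\bullet$ be the \v Cech nerve of an affine \'etale cover of $\Mb$. Then $\pi_0K_{U_\bullet}$ is a resolution of $\Z[[q]]$, by descent modulo each power of $q$. It remains exact after inverting $q$. Since $M$ is perfect, this gives \eqref{esec}.

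For the unit datum, we get a sheaf $\OO$ of even weakly periodic $E_\infty$-rings with $\pi_{2t}\OO=\omega^t$. Its formal group is identified with that of the universal curve over $B^\circ$ and over $\widehat B$. The two identifications agree over $\widehat B[q^{-1}]$, because the orientation of $\mathbf E$ is that of the multiplicative group. Hence they glue, naturally in $U$. By Davies' uniqueness theorem \cite{davies}, a sheaf of $E_\infty$-rings on the \'etale site of $\Mb$ which defines natural elliptic cohomology theories in this way is equivalent to the Goerss--Hopkins--Miller sheaf. This proves the first assertion.

Finally, $\mathcal G(U)$ is perfect over $\OO(U)$, because $B$ is regular of finite dimension.
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{tmain}
There is a global $E_\infty$-ring $\Tmf$, defined for all compact Lie groups, with maps of global $E_\infty$-rings to $\TMF$ and $\KU[[q]]$, and with the following properties.
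\begin{enumerate}
\item[(i)] Its underlying $E_\infty$-ring is $Tmf$.
\item[(ii)] For every compact Lie group $G$ and every finite $G$-spectrum $Z$, the $Tmf$-module $F(Z,\Tmf)^G$ is dualizable. In particular, each group $\Tmf_G^n(Z)$ is finitely generated.
\item[(iii)] The map $\Tmf[\Delta^{-24}]\to\TMF$ is a global equivalence.
\item[(iv)] The connective cover $\mathbf{tmf}=\tau_{\geq0}\Tmf$ is a global $E_\infty$-ring with underlying ring $tmf$. All groups $\pi_n^G\mathbf{tmf}$ are finitely generated, and $\mathbf{tmf}[\Delta^{-24}]\simeq\TMF$.
\end{enumerate}
\end{theorem}

\begin{proof}
We take \eqref{edef}. Part (i) is in Lemma \ref{lglue}.

Fix $G$. By Theorem \ref{tfin}(ii), the modules $\RR^G$, for $\Spec R$ \'etale over $\M^{or}$, form a perfect complex $\mathcal G^\circ$. Its global sections are $\TMF^G$, since limits commute with limits. The map \eqref{eclass} is flat. Applying Theorem \ref{tfin}(ii) to both projections from $\Spec R\times_{\M^{or}}\Spec KU((q))$, we see that $\mathcal G^\circ$ pulls back to $\KU((q))^G$. So by Theorem \ref{tfin}(i), $\mathcal G^\circ$ and $M=\KU[[q]]^G$ form a gluing datum. By \eqref{esec}, $\Tmf^G=\Gamma(\mathcal G)$.

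Mathew and Meier \cite[Theorem 7.2]{mm} proved that $\Gamma$ is a symmetric monoidal equivalence from quasi-coherent sheaves on the spectral stack $\Mb$ to $Tmf$-modules. Hence $\Tmf^G$ is dualizable, and
$$TMF\otimes_{Tmf}\Tmf^G\simeq\Gamma(\mathcal G^\circ)=\TMF^G.$$
Since $TMF=Tmf[\Delta^{-24}]$, this proves (iii).

Every finite $G$-spectrum lies in the thick subcategory generated by the orbits $G/H_+$, and the groups $\pi_nTmf$ are finitely generated \cite{konter}. This proves (ii).

The connective cover of global spectra is lax symmetric monoidal and is computed on fixed points \cite[Section 4.4]{schwede}. It does not affect the result of inverting a class of positive degree. This proves (iv).
\end{proof}

\section{Some computations and remarks}\label{sex}

We begin with tori. Let $\tau$ be the standard character of $U(1)$, and let $p:\overline{\mathcal E}\to\Mb$ be the universal generalized elliptic curve with irreducible fibers.

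\begin{theorem}\label{tcircle}
For $m\geq1$, there is a descent spectral sequence
$$H^s(\overline{\mathcal E},\OO(me)\otimes\omega^t)\Rightarrow\pi_{2t-s}(\Tmf\wedge S^{m\tau})^{U(1)}.$$
Moreover,
$$\Tmf^{U(1)^r}\simeq\bigvee_{S\subseteq\{1,\dots,r\}}\Sigma^{|S|}Tmf.$$
\end{theorem}

\begin{proof}
By Theorem \ref{tlmn} and \eqref{erho}, $(\Tmf\wedge S^{m\tau})^{U(1)}$ comes from the gluing datum given by the direct images of $\OO(me)$ from the universal oriented curve and from $\mathbf C$. Since $R^1p_*\OO(me)=0$, the glued sheaf is even, with $\pi_{2t}=p_*\OO(me)\otimes\omega^t$. This gives the spectral sequence.

For $m=1$, we have $p_*\OO(e)=\OO$. So the composite
$$Tmf\to\Tmf^{U(1)}\to(\Tmf\wedge S^\tau)^{U(1)}$$
is an equivalence. The fiber of the second map is $(\Tmf\wedge U(1)_+)^{U(1)}$, which is $\Sigma Tmf$ by the Wirthm\"uller isomorphism. This settles $r=1$.

In general, consider the product map from the $r$-fold tensor power of $\Tmf^{U(1)}$ over $Tmf$ to $\Tmf^{U(1)^r}$. It comes from a map of perfect complexes on $\Mb$. That map is an equivalence over $\M$ and over $\Z[[q]]$, by the K\"unneth formula and (a).
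\end{proof}

\noindent
{\bf Comment:} After multiplication by the $m$th power of the theta function, the sections of $\OO(me)\otimes\omega^t$ on $\overline{\mathcal E}$ are weak Jacobi forms of index $m/2$. So these spectra are non-periodic versions of the topological Jacobi forms of \cite{bm}.

\vspace{3mm}
Next let $G$ be finite. For $g\in G$ with centralizer $C(g)$, a $G$-space $Z$, and $r\in\Q$, write $K^*_{C(g)}(Z^g)_r$ for the summand of equivariant K-theory on which $g$ acts by $e^{2\pi ir}$.

\begin{theorem}\label{tfinite}
For a finite group $G$ and a finite $G$-complex $Z$,
\begin{equation}\label{edev}
\KU[[q]]_G^*(Z)\cong\prod_{[g]}\ \prod_{r\in\Q,\ r\geq0}K^*_{C(g)}(Z^g)_r\,q^r.
\end{equation}
For a finite abelian group $A$, the ring $\Tmf^A$ is the global sections of an even sheaf of $E_\infty$-rings whose $\pi_0$ defines a finite flat cover $\Mb_A\to\Mb$ of degree $|A|^2$. Over $\M$, this cover is $\Hom(A^*,\mathcal E)$, where $\mathcal E$ is the universal elliptic curve. After inverting $|A|$, it is the normalization of $\Mb$ in $\Hom(A^*,\mathcal E)$.
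\end{theorem}

\begin{proof}
If $A$ is finite, the cells are the points $a\in A$, and \eqref{emon} becomes
\begin{equation}\label{ema}
M_a=\{(\chi,r)\in A^*\times\Q_{\geq0}\mid\chi(a)=e^{2\pi ir}\},\qquad q=(0,1).
\end{equation}
By \eqref{echart}, $\KU[[q]]^A$ is then naturally the product, over $a$ and $r\geq0$, of the summands of \eqref{eku} spanned by the characters with $\chi(a)=e^{2\pi ir}$.

So \eqref{ekan} is a limit over pairs $(G/A\to Z,\ a\in A)$. The pairs with $a$ conjugate to $g$ form a category equivalent to that of $C(g)$-maps $C(g)/A\to Z^g$ with $A$ abelian and $g\in A$. This category is cofinal among all abelian orbits over $Z^g$, since $A\mapsto A\langle g\rangle$ is left adjoint to the inclusion. The limit of \eqref{eku} over it is therefore the $C(g)$-equivariant K-theory of $Z^g$. Passing to summands gives \eqref{edev}.

By \eqref{ema}, $\Z[M_a]$ is free of rank $|A|$ over $\Z[q]$. So $\KU[[q]]^A$ is even and free of rank $|A|^2$, and Lemma \ref{lglue} gives the cover $\Mb_A$. The monoid $M_a$ is the product of $\N$ with a subgroup of $A^*$. Hence $\Mb_A$ is regular along the cusps once $|A|$ is inverted. Away from the cusps it is then \'etale over $\M$. It is therefore the normalization.
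\end{proof}

\noindent
{\bf Comment:} For $A=\Z/n$, the stack $\Mb_A[1/n]$ is the disjoint union of the compactified modular curves $\Mb_1(d)[1/n]$ for $d\mid n$. For $A=(\Z/n)^2$, the curve $\Mb(n)$ is a component. Thus the fixed points of the single global ring $\Tmf$ contain $E_\infty$-rings with the same descent $E_2$-terms as the spectra $Tmf_1(n)$ and $Tmf(n)$ of \cite{hl}. Here they arise from rings defined without inverting $n$.

\vspace{3mm}
For $A=\Z/p^r$, inverting $q$ in \eqref{ema} gives back the ring \eqref{ekm}. Before $q$ is inverted, the theory does not come from a $p$-divisible group, because the K\"unneth formula fails. For example, the factor of $\pi_0\KU[[q]]^{\Z/2}$ at the non-trivial element is $\Z[[q^{1/2}]]$. The factor of $\pi_0\KU[[q]]^{\Z/2\times\Z/2}$ at the diagonal element contains two square roots of $q$, and it also contains their ratio, which is a character with $r=0$. This ratio does not lie in the tensor square of $\Z[[q^{1/2}]]$ over $\Z[[q]]$.

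\end{document}
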